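\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\va}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\di}{div}

\begin{document}
\title{The inviscid limit of spherically symmetric compressible flows with constant viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the vanishing viscosity limit for the isentropic compressible Navier--Stokes equations in $\R^N$, $N\ge2$, with constant viscosity coefficients and large spherically symmetric data. Our first result is that, for every adiabatic exponent $\gamma>1$, a bound on the initial energy alone implies strong convergence, along a subsequence, to a finite energy solution of the Euler equations. The limit solves the equations across the origin, and it may contain vacuum. Our second result is that, away from the origin, the limit satisfies the local energy inequality wherever its cubic moments are locally integrable. No estimate for the gradient of the density is assumed or used. Its place is taken by an estimate for the material derivative of the velocity that is uniform in the viscosity.
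\end{abstract}

\section{Introduction}

The Euler equations describe a gas whose internal friction is neglected. Their solutions form shocks, and weak solutions are not unique. The physically relevant ones are expected to be limits of viscous flows as the viscosity tends to zero. This was justified for a single shock layer by Gilbarg \cite{Gi} and for shock data by Hoff--Liu \cite{HL}. For large data with no prescribed wave pattern, the main tool is the compensated compactness method of Murat and Tartar \cite{Mu,Ta}. It was developed for isentropic gas dynamics, with artificial viscosity or numerical schemes, by DiPerna \cite{Di}, Ding--Chen--Luo \cite{DCL} and Lions--Perthame--Tadmor--Souganidis \cite{LPT,LPS}. LeFloch--Westdickenberg \cite{LW} extended it to solutions of finite energy.

For the physical viscosity in one dimension, the limit was established by Chen--Perepelitsa \cite{CP1}. The difficulty is that the entropy production contains the product $\va\rho_xu_x$, while the energy controls only $\sqrt\va u_x$. They bound the missing factor by an estimate going back to Kanel' \cite{Ka}, which requires a uniform bound on $\va^2\int\rho_x^2\rho^{-3}dx$ at the initial time.

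For spherically symmetric flows in $\R^N$, solutions of the Euler equations were constructed by artificial viscosity in \cite{CP2,Sc}. Chen--Wang \cite{CW} obtained them as limits of Navier--Stokes flows whose viscosity is proportional to the density; see also \cite{CHWY} for self-gravitating gases. Such viscosities satisfy the Bresch--Desjardins relation \cite{BD}, which restores the estimate for $\nabla\rho$. Constant viscosities do not satisfy it. To our knowledge the inviscid limit for constant viscosities has remained open, although global weak solutions of the viscous problem have been available since the work of Hoff \cite{H1} and Jiang--Zhang \cite{JZ}.

The purpose of this paper is to establish this limit. The method starts from an idea in the theory of blow-up criteria, used by Huang--Wang--Wen \cite{HWW} for compressible liquid crystal flows, following Hoff \cite{H2} and Sun--Wang--Zhang \cite{SWZ}. Once the part of the velocity generated by the pressure is removed, the material derivative of the velocity can be estimated without differentiating the density.

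Let $N\ge2$ and $0<\va\le1$. The system under consideration is
\begin{align}
\rho_t+\di(\rho\mathbf u)&=0,\label{ns1}\\
(\rho\mathbf u)_t+\di(\rho\mathbf u\otimes\mathbf u)+\nabla P&=\va\big(\mu\Delta\mathbf u+(\mu+\lambda)\nabla\di\mathbf u\big),\label{ns2}
\end{align}
where $\rho$ is the density, $\mathbf u$ the velocity, and $P=\kappa\rho^\gamma$ the pressure. We assume that $\gamma>1$ and that $\mu,\lambda$ are constants with
\[
\mu>0,\qquad 2\mu+N\lambda\ge0.
\]
After rescaling $\rho$ and $\va$, we may take $2\mu+\lambda=1$ and $\kappa=\theta^2/\gamma$, where $\theta=(\gamma-1)/2$. Put $r=|x|$ and $k=N-1$. For $\rho=\rho(t,r)$ and $\mathbf u=u(t,r)x/r$, the system becomes
\begin{equation}\label{rad}
\rho_t+(\rho u)_r+\frac kr\rho u=0,\qquad
\rho(u_t+uu_r)+P_r=\va\Big(u_r+\frac kru\Big)_r.
\end{equation}
Two special cases show where the problem lies.

(i) If $\va=0$, these are the Euler equations. The terms containing $k/r$ amplify converging waves, so no uniform bound on the solution can be expected.

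(ii) If $k=0$, this is the system of \cite{CP1}. In general, $v=u+\va\rho_r/\rho^2$ satisfies
\[
v_t+uv_r+\frac{P_r}\rho=\frac kr\,u(v-u).
\]
For $k=0$, testing with $\rho v$ gives the estimate for $\rho_r$. For $k>0$, it leaves a cubic term of no definite sign.

Smooth solutions of \eqref{ns1}--\eqref{ns2} can implode at the origin \cite{MRRS}. As in the construction of weak solutions, we therefore begin with flows in annuli $0<a<r<b$, under the boundary condition
\begin{equation}\label{bc}
u(t,a)=u(t,b)=0.
\end{equation}
By an \emph{annular flow} we mean a smooth solution of \eqref{rad}--\eqref{bc} on $[0,\infty)\times[a,b]$ with $\rho>0$. It is classical that smooth compatible data with positive density generate such a flow; see, for instance, \cite{DWYZ} and the references there.

We now fix the notation. Let $\bar\rho\ge0$ be the density at infinity, and let $m=\rho u$ and $\mathbf m=mx/r$. An annular flow is extended by $(\rho,m)=(\bar\rho,0)$ outside its annulus. For radial functions we drop the area of the unit sphere and write $dx=r^kdr$. Set
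\[
e(\rho)=\frac{P(\rho)-P(\bar\rho)-P'(\bar\rho)(\rho-\bar\rho)}{\gamma-1},\qquad
\E=\frac{m^2}{2\rho}+e(\rho),\qquad E(t)=\int\E\,dx.
\]
When $\rho=0$, we put $u=0$, and $m^2/\rho$ means $0$ if $m=0$ and $+\infty$ otherwise. Finally, let
\[
z=\rho^\theta,\qquad V=|u|+z,\qquad \Q=\{(t,r):t>0,\ r>0\}.
\]

\begin{definition}\label{def}
A spherically symmetric pair $(\rho,\mathbf m)$ is a \emph{finite energy solution of the Euler equations} with data $(\rho_0,\mathbf m_0)$ if $\rho\ge0$, $E\in L^\infty(0,\infty)$, and
\begin{gather*}
\int_0^\infty\!\!\int_{\R^N}(\rho\varphi_t+\mathbf m\cdot\nabla\varphi)\,dxdt+\int_{\R^N}\rho_0\varphi(0)\,dx=0,\\
\int_0^\infty\!\!\int_{\R^N}\Big(\mathbf m\cdot\Phi_t+\frac{\mathbf m\otimes\mathbf m}\rho:\nabla\Phi+P\di\Phi\Big)dxdt+\int_{\R^N}\mathbf m_0\cdot\Phi(0)\,dx=0
\end{gather*}
for all scalar functions $\varphi$ and vector fields $\Phi$ in $C_c^\infty([0,\infty)\times\R^N)$.
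\end{definition}

Our first theorem establishes the limit.

\begin{theorem}\label{main}
Let $N\ge2$, $\gamma>1$ and $\bar\rho\ge0$. Let $(\rho^n,u^n)$ be annular flows with parameters $\va_n\to0$, $a_n\to0$ and $b_n\to\infty$. Assume that
\begin{equation}\label{hyp}
E^n(0)\le E_0<\infty,
\end{equation}
and that the initial data converge to $(\rho_0,\mathbf m_0)$ in the sense of distributions. Then a subsequence of $(\rho^n,\mathbf m^n)$ converges, almost everywhere and in $L^1_\loc([0,\infty)\times\R^N)$, to a finite energy solution $(\rho,\mathbf m)$ of the Euler equations with data $(\rho_0,\mathbf m_0)$. Moreover,
\begin{enumerate}
\item[\rm(i)] $E(t)\le\limsup_nE^n(0)$ for a.e.\ $t>0$;
\item[\rm(ii)] $\rho^n(u^n)^2\to\rho u^2$ and $P(\rho^n)\to P(\rho)$ in $L^1_\loc(\Q)$;
\item[\rm(iii)] $\rho^{\gamma+1}+\rho V^p\in L^1_\loc(\Q)$ for every $0\le p<3$.
\end{enumerate}
\end{theorem}

No relation among $\va_n$, $a_n$ and $b_n$ is required, and the initial densities may oscillate or approach vacuum on arbitrarily small scales. By truncation and mollification, every spherically symmetric datum of finite energy is a limit of admissible data, with convergence of the energies.

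Weak solutions in the whole space are constructed by removing a shrinking ball around the origin at fixed viscosity \cite{H1,JZ}. Since Theorem \ref{main} is uniform in the annulus, it applies to every limit of annular flows.

\begin{corollary}\label{whole}
For each $\va\in(0,1]$, let $(\rho^\va,\mathbf m^\va)$ be the distributional limit of a sequence of annular flows with viscosity $\va$, with $a\to0$ and $b\to\infty$, and with initial energy at most $E_0$. Suppose that their initial data converge in distributions to $(\rho_0^\va,\mathbf m_0^\va)$, and that these converge in distributions to $(\rho_0,\mathbf m_0)$ as $\va\to0$. Then every sequence $\va_n\to0$ has a subsequence along which $(\rho^\va,\mathbf m^\va)$ converges in $L^1_\loc([0,\infty)\times\R^N)$ to a finite energy solution of the Euler equations with data $(\rho_0,\mathbf m_0)$.
\end{corollary}

An inequality for the total energy does not by itself exclude expansion shocks. Our second theorem does.

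\begin{theorem}\label{adm}
Let $(\rho,m)$ be a limit given by Theorem \ref{main} or Corollary \ref{whole}. In every open subset of $\Q$ in which $\rho V^3$ is locally integrable,
\begin{equation}\label{locen}
\partial_t\Big[r^k\Big(\frac12\rho u^2+\frac P{\gamma-1}\Big)\Big]+\partial_r\Big[r^k\Big(\frac12\rho u^2+\frac{\gamma P}{\gamma-1}\Big)u\Big]\le0
\end{equation}
in the sense of distributions. In particular, this holds wherever $\rho$ and $u$ are locally bounded.
\end{theorem}

\begin{remark}
(a) The proofs also apply to $k=0$, with $r\in\R$ and $a_n\to-\infty$. For equal end states they give the convergence theorem of \cite{CP1} without the hypotheses made there on $\rho_x$ and on $\int\rho|u|\,dx$.

(b) We do not obtain the endpoint $p=3$ in Theorem \ref{main}(iii), which is known for the viscosities of \cite{CP1,CW}. Lemma \ref{cubic} shows that it is not needed for compactness.

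(c) We make no claim about uniqueness of the limit, or about weak Navier--Stokes solutions that are not limits of annular flows.
\end{remark}

The proof has three main steps. Let $\dot u=u_t+uu_r$, and let $G=\va\di\mathbf u-P$ be the effective viscous flux.

(1) In \cite{HWW,SWZ}, the velocity is split into a part driven by $\nabla P$ and a part driven by the acceleration. In spherical symmetry this splitting is the identity $\rho\dot u=G_r$. The bounds for $\sqrt\rho\,\dot u$ obtained there depend on $\sup\rho$ and on the viscosity. We remove both dependences by following the quantity $H(G)-H(-P)$, where $H$ is convex and has linear growth. The cubic terms are then controlled by the energy dissipation, and $\va\iint H''(G)\rho\dot u^2$ is bounded uniformly. See Lemma \ref{key}. The use of a bounded multiplier $H'$ is modeled on the estimates of Boccardo--Gallou\"et \cite{BG} for equations with $L^1$ data. The parabolic equation for $G$ in one dimension has been exploited, for instance, in \cite{CDNP}.

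(2) In the viscous term of an entropy balance, we compare the entropy multiplier at the pressure $P$ with its value at the pressure $-G$. Every occurrence of $\rho_r$ is then contained in an exact derivative, and the remainder is controlled by (1). See Lemma \ref{visc}.

(3) We deduce higher integrability and compactness of the entropy production, and apply the reduction theorem of \cite{CP1}.

Section 2 contains the uniform estimates. Theorem \ref{main} and Corollary \ref{whole} are proved in Section 3, and Theorem \ref{adm} in Section 4.

\section{A {\em priori} estimates}

In this section $(\rho,u)$ is the $n$-th flow of Theorem \ref{main}, and the index is omitted. Constants $C$ may depend on $N,\gamma,\bar\rho,E_0$ and on fixed sets, exponents and test functions, but not on $n$. A compact subset of $\Q$ lies in $\{a_n<r<b_n\}$ for large $n$, and only such $n$ are considered. We write $\di f=f_r+kf/r$ and $\dot f=f_t+uf_r$, and put
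\[
D=\di u,\qquad S=u_r^2+\frac{ku^2}{r^2},\qquad G=\va D-P.
\]
Thus $D^2\le NS$, and \eqref{rad} reads
\begin{equation}\label{eq}
\dot\rho=-\rho D,\qquad \rho\dot u=G_r.
\end{equation}

We recall the weak entropies of the Euler equations \cite{LPT}. Let $\ell=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$, and let $\langle\cdot\rangle$ denote the average over $s\in(-1,1)$ with weight $(1-s^2)^\ell$. For a function $\psi$ on $\R$, set
\begin{align*}
\eta^\psi&=\rho\langle\psi(u+zs)\rangle,&
q^\psi&=\rho\langle(u+\theta zs)\psi(u+zs)\rangle,\\
h^\psi&=\langle\psi'(u+zs)\rangle,&
j^\psi&=\theta\rho z\big\langle s\,[\psi(u+zs)-u\psi'(u+zs)]\big\rangle.
\end{align*}
Then $(\eta^\psi,q^\psi)$ is an entropy pair of the one-dimensional Euler equations. In the variables $(\rho,u)$ we have $\partial_u\eta^\psi=\rho h^\psi$ and $q^\psi-\rho u\,\partial_\rho\eta^\psi=j^\psi$. The chain rule therefore gives
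\begin{equation}\label{bal}
\eta^\psi_t+\di q^\psi=\frac kr j^\psi+\va h^\psi D_r.
\end{equation}
For $\psi=s^2/2$, the pair consists of the energy and the flux in \eqref{locen}, and $j^\psi=0$.

Suppose that $\psi$ has compact support. Then all these functions vanish unless $|u|\le C+z$, and only an interval of values of $s$ of length $C/z$ contributes. With $\sigma=\min\{1,1+\ell\}$, it follows that
\begin{equation}\label{cpt}
|\eta^\psi|\le C\rho(1+z)^{-\sigma},\qquad |q^\psi|\le C\rho(1+z)^{1-\sigma},\qquad |j^\psi|\le C(\rho+\rho^\gamma).
\end{equation}
Here $C$ depends on the support of $\psi$ and on $\|\psi\|_{L^\infty}$, and in the last bound also on $\|\psi'\|_{L^\infty}$. We put
\[
\alpha=\theta(1-\sigma)=\max\Big\{0,\frac{\gamma-3}4\Big\}.
\]

The result of this section is the following.

\begin{theorem}\label{apr}
Let $Q\subset\Q$ be compact and let $0<\delta<\frac12$. Then
\begin{gather}
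\limsup_{n\to\infty}\iint_Q\rho^{\gamma+1}\,drdt<\infty,\label{hp}\\
\sup_{L\ge1}\ \limsup_{n\to\infty}\iint_Q\rho V^2\min\{V,L\}^{1-\delta}\,drdt<\infty.\label{hu}
\end{gather}
For each $\psi\in C_c^\infty(\R)$, the sequence $\eta^\psi_t+q^\psi_r$ is precompact in $H^{-1}_\loc(\Q)$.
\end{theorem}

We prove it through a series of lemmas.

\begin{lemma}[energy]\label{en}
For $t>0$,
\begin{equation}\label{energy}
E(t)+\va\int_0^t\!\!\int S\,dxdt'\le E^n(0)\le E_0.
\end{equation}
Moreover, with $s_0=2\bar\rho^{\,\theta}+2$,
\begin{equation}\label{far}
\rho(1+V^2)\le C(1+\E)\ \text{ everywhere},\qquad \rho(1+V^2)\le C\E\ \text{ if }V\ge s_0.
\end{equation}
\end{lemma}

\begin{proof}
Multiplying the momentum equation by $u$ gives $E'+\va\int D^2dx=0$. Since $r^k(D^2-S)=k(r^{k-1}u^2)_r$, condition \eqref{bc} gives $\int D^2dx=\int S\,dx$. This proves \eqref{energy}.

If $z\ge2\bar\rho^{\,\theta}+1$, then $\rho+\rho z^2=\rho+\rho^\gamma\le Ce(\rho)$. If $z<2\bar\rho^{\,\theta}+1$ and $V\ge s_0$, then $|u|\ge1$, so $\rho(1+V^2)\le C\rho u^2$. In the remaining case $\rho(1+V^2)$ is bounded. This proves \eqref{far}.
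\end{proof}

The next lemma is the substitute for an estimate of $\rho_r$.

\begin{lemma}[material derivative]\label{key}
Let $w$ be continuous on $(0,\infty)$, with $0\le w(y)\le1/y$ and $\int_0^\infty w\,dy\le B$. Then, for $0<\tau<T$,
\begin{equation}\label{mat}
\va\int_\tau^T\!\!\int w(\va+|G|)\,\rho\dot u^2\,dxdt\le C,
\end{equation}
where $C$ depends on $w$ only through $B$.
\end{lemma}

\begin{proof}
Define $H\in C^2(\R)$ by $H(0)=H'(0)=0$ and $H''(y)=w(\va+|y|)$. Then
\begin{equation}\label{H}
|H'|\le B,\qquad 0\le H''(y)\le\min\{\va^{-1},|y|^{-1}\}.
\end{equation}
Put $W=H(G)-H(-P)$.

\emph{Step 1. The equation for $W$.} Direct computation gives $\dot D=\di\dot u-S$ and $\dot P=-\gamma PD$. Hence
\[
\dot G=\va\di\dot u-\va S+\gamma PD.
\]
By \eqref{eq}, $H'(G)\di\dot u=\di(H'(G)\dot u)-H''(G)\rho\dot u^2$. Therefore
\begin{equation}\label{W}
\begin{split}
&W_t+\di\big(uW-\va H'(G)\dot u\big)+\va H''(G)\rho\dot u^2\\
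&\qquad=-\va H'(G)S+WD+\gamma PD\big(H'(G)-H'(-P)\big).
\end{split}
\end{equation}

\emph{Step 2. The right side of \eqref{W}.} Since $G+P=\va D$, we have $|W|\le B\va|D|$. We claim that
\[
P\,|H'(G)-H'(-P)|\le(4B+2)\,\va|D|.
\]
If $\va|D|\ge P/2$, this follows from $|H'|\le B$. Otherwise $|y|\ge P/2$ on the segment between $-P$ and $G$, so $H''\le2/P$ there, and the claim follows again. Thus the right side of \eqref{W} is bounded by $C\va S$. Both $u$ and $\dot u$ vanish at $r=a$ and $r=b$. Integrating over the annulus, we obtain
\begin{equation}\label{W2}
\frac d{dt}\int W\,dx+\va\int H''(G)\rho\dot u^2\,dx\le C\va\int S\,dx.
\end{equation}

\emph{Step 3. The integral of $W$.} Let $\bar P=P(\bar\rho)$. Taylor's formula and \eqref{H} give $|W-\va DH'(-P)|\le\va D^2/2$. Since $\int D\,dx=0$, it follows that
\[
\Big|\int W\,dx\Big|\le\va\int D^2dx+\va\int|H'(-P)-H'(-\bar P)|^2dx.
\]
The last integrand is at most $C\va^{-1}e(\rho)$. Indeed, if $\bar\rho=0$, it is at most $BP/\va$ by \eqref{H}. If $\bar\rho>0$, then \eqref{H} bounds it by $C\min\{1,|\rho-\bar\rho|^2\}\le Ce(\rho)$. Hence
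\[
\Big|\int W\,dx\Big|\le C\Big(E_0+\va\int S\,dx\Big).
\]
Multiply \eqref{W2} by a nonnegative $\zeta\in C_c^\infty(0,T+1)$ that equals $1$ on $[\tau,T]$, integrate in time, and use \eqref{energy}. This gives \eqref{mat}.
\end{proof}

We now turn to the last term of \eqref{bal}. For $0<\delta<\frac12$, $\Lambda\ge1$ and $y>0$, put
\[
\beta=\frac{\delta\theta}\gamma,\qquad Y=\kappa\Lambda^{\gamma/\theta},\qquad \vartheta_\Lambda(y)=\min\Big\{\frac yY,\frac Yy\Big\}^\beta.
\]
Also put $M=\max\{P,|G|\}$ and $Z=(M/\kappa)^{\theta/\gamma}$.

\begin{lemma}[viscous term]\label{visc}
Let $\psi\in C^3(\R)$ have bounded first derivative, and assume that
\begin{equation}\label{psi}
|\psi''(s)|\le A(1+|s|/\Lambda)^{-\delta},\qquad|\psi'''(s)|\le A/\Lambda.
\end{equation}
Then
\begin{equation}\label{dec}
\va h^\psi D_r=F_r-\va\,\Xi\,u_rD+R,
\end{equation}
where
\begin{enumerate}
\item[\rm(i)] $F\to0$ in $L^2_\loc(\Q)$ as $n\to\infty$;
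\item[\rm(ii)] $\Xi$ is an average of values of $\psi''$ on $[u-Z,u+Z]$; in particular $|\Xi|\le A$;
\item[\rm(iii)] for $0<\tau<T$ and every compact $Q\subset[\tau,T]\times(0,\infty)$,
\[
\limsup_{n\to\infty}\iint_Q|R|\,dxdt\le C\limsup_{n\to\infty}\Big(\va\int_0^\infty\!\!\int D^2\vartheta_\Lambda(M)\,dxdt\Big)^{1/2}.
\]
\end{enumerate}
The constant in {\rm(iii)} depends on $A,\delta,\tau,T$, but not on $\Lambda$, $Q$ or $\|\psi'\|_{L^\infty}$.
\end{lemma}

\begin{proof}
\emph{Step 1. The decomposition.} We regard the multiplier as a function of the pressure and extend it to negative pressures. For $y\in\R$, put
\[
z(y)=(y_+/\kappa)^{\theta/\gamma},\qquad g(y,u)=\langle\psi'(u+z(y)s)\rangle.
\]
Then $g$ and $g_u$ are continuous, and $h^\psi=g(P,u)$. Let
\[
F=\int_{-G}^Pg(y,u)\,dy.
\]
Differentiation gives
\[
F_r=g(P,u)P_r+g(-G,u)G_r+u_r\int_{-G}^Pg_u(y,u)\,dy.
\]
Since $\va D_r=P_r+G_r$ and $G_r=\rho\dot u$, we obtain \eqref{dec} with
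\[
\Xi=\int_0^1g_u(P-\xi\va D,u)\,d\xi,\qquad R=\big(g(P,u)-g(-G,u)\big)\rho\dot u.
\]
Assertion (ii) follows from $g_u=\langle\psi''(u+z(y)s)\rangle$. Assertion (i) follows from $|F|\le\va|D|\,\|\psi'\|_{L^\infty}$ and \eqref{energy}.

\emph{Step 2. The derivative of $g$ in $y$.} Since $\langle s\rangle=0$, the bound on $\psi'''$ gives $|\langle s\psi''(u+zs)\rangle|\le Az/\Lambda$. On the other hand, the weight $(1-s^2)^\ell$ is square integrable, and $2\delta<1$. Hence
\[
|\langle s\psi''(u+zs)\rangle|\le C\Big(\int_{-1}^1\Big|\frac{u+zs}\Lambda\Big|^{-2\delta}ds\Big)^{1/2}\le C\Big(\frac\Lambda z\Big)^\delta.
\]
For $z=z(y)$, these two bounds give $|\langle s\psi''(u+zs)\rangle|\le C\vartheta(y)$, where $\vartheta=\vartheta_\Lambda$. Also $z'(y)=Cy^{-\frac12-\frac1{2\gamma}}$. Thus
\begin{equation}\label{gy}
|g_y(y,u)|\le C\vartheta(y)\,y^{-\frac12-\frac1{2\gamma}}\quad\text{for }y>0,
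\end{equation}
while $g$ does not depend on $y$ for $y\le0$.

\emph{Step 3. The estimate of $R$.} We claim that
\begin{equation}\label{gd}
|g(P,u)-g(-G,u)|\le C\va|D|\,\vartheta(M)M^{-\frac12-\frac1{2\gamma}}.
\end{equation}
If $\va|D|\le M/2$, then both $P$ and $-G$ lie in $[M/2,M]$, and \eqref{gd} follows from \eqref{gy}. If $\va|D|>M/2$, we use $\vartheta(y)\le(M/y)^\beta\vartheta(M)$ for $y\le M$. Since $\frac12+\frac1{2\gamma}+\beta<1$,
\[
|g(P,u)-g(-G,u)|\le\int_0^M|g_y|\,dy\le C\vartheta(M)M^{\frac12-\frac1{2\gamma}},
\]
which again gives \eqref{gd}.

Let $w(y)=\vartheta(y)/y$. Then $w$ is decreasing, $y^2w(y)$ is increasing, $w\le1/y$, and $\int_0^\infty w\,dy=2/\beta$. As $\rho\le CM^{1/\gamma}$, \eqref{gd} yields
\[
\rho\,|g(P,u)-g(-G,u)|^2\le C\va^2D^2\vartheta(M)w(M).
\]
If $M\ge\va$, then $w(M)\le4w(2M)\le4w(\va+|G|)$. If $M<\va$, then $\va|D|\le2M$ gives
\[
\va^2D^2w(M)\le4M^2w(M)\le16\va^2w(2\va)\le16\va^2w(\va+|G|).
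\]
In both cases,
\[
|R|\le C\big[\va+\va D^2\vartheta(M)\big]^{1/2}\big[\va\,w(\va+|G|)\rho\dot u^2\big]^{1/2}.
\]
Now (iii) follows from the Cauchy--Schwarz inequality and Lemma \ref{key} with $B=2/\beta$, because $\va\iint_Qdxdt\to0$.
\end{proof}

Since $\vartheta_\Lambda\le1$, Lemmas \ref{en} and \ref{visc} imply that
\begin{equation}\label{rem}
\limsup_{n\to\infty}\iint_Q\big(\va|\Xi u_rD|+|R|\big)\,dxdt\le C(A,\delta,\tau,T).
\end{equation}

The estimate for the density is obtained by the usual interaction argument; compare \cite{CP1,LW}.

\begin{lemma}\label{pres}
Estimate \eqref{hp} holds.
\end{lemma}

\begin{proof}
Let $\omega\in C_c^\infty(0,\infty)$ with $0\le\omega\le1$, and let $K$ be its support. Set
\[
X=\int_0^r\omega\rho\,dr',\qquad X_1=\int_0^r\Big(\omega'-\frac{k\omega}{r'}\Big)m\,dr'.
\]
Both functions are bounded by Lemma \ref{en}, and $X_t=-\omega m+X_1$. Multiply the equation $m_t+(\rho u^2-G)_r=-k\rho u^2/r$ by $\omega X$ and integrate with respect to $dr$. The terms $\omega^2m^2$ cancel, and we find
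\[
-\int\omega^2\rho G\,dr=\frac d{dt}\int\omega Xm\,dr-\int\Big(\omega X_1m+\omega'X(\rho u^2-G)-\frac kr\omega X\rho u^2\Big)dr.
\]
By Lemma \ref{en}, it follows that
\[
\kappa\int_0^T\!\!\int\omega^2\rho^{\gamma+1}drdt\le C+C\va\int_0^T\!\!\int_KD^2\,drdt+\va\int_0^T\!\!\int\omega^2\rho^2\,drdt.
\]
Since $\rho^2\le1+\rho^{\gamma+1}$, the last term can be absorbed for small $\va$.
\end{proof}

For the velocity we use odd generating functions, as in \cite{LPT,CP1,CW}. The choice made there is $\psi=s|s|$. It is excluded by \eqref{psi}, so we need the relevant inequalities for a larger class.

\begin{lemma}\label{odd}
Let $f\ge0$ be continuous, even, and concave on $[0,\infty)$, and let $\psi(s)=\int_0^sf$. Then, with $C$ depending only on $\gamma$,
\[
|\eta^\psi|\le\rho Vf(V),\qquad C^{-1}\rho V^2f(V)\le q^\psi\le C\rho V^2f(V),\qquad j^\psi\ge0.
\]
\end{lemma}

\begin{proof}
On $(0,\infty)$, the function $f$ is nondecreasing and $f(s)/s$ is nonincreasing. The upper bounds follow from $|\psi(s)|\le|s|f(s)$. Since $q^\psi$ and $j^\psi$ are even in $u$, we may assume $u\ge0$. For $0<s<1$, put
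\[
y=zs,\qquad I_1=\int_{y-u}^{y+u}f,\qquad I_2=\int_{u-y}^{u+y}f.
\]
Pairing $s$ with $-s$ gives
\[
q^\psi=\rho\big\langle1_{s>0}(uI_1+\theta yI_2)\big\rangle,\qquad
j^\psi=\theta\rho\big\langle1_{s>0}\,y\,[I_2-uf(u+y)+uf(u-y)]\big\rangle.
\]
We have $f(\xi)\ge\xi f(u+y)/(u+y)$ for $0\le\xi\le u+y$. Hence $I_1\ge\frac u2f(u+y)$ and $I_2\ge\frac y2f(u+y)$. Since $f(u+y)\ge sf(V)$, the lower bound for $q^\psi$ follows.

It remains to show that the bracket in $j^\psi$ is nonnegative. If $y\ge u$, then
\[
I_2\ge\int_0^{u+y}f\ge\frac{u+y}2f(u+y)\ge uf(u+y).
\]
If $y<u$, concavity gives $I_2\ge y\,(f(u+y)+f(u-y))$. The bracket is then at least $(u+y)f(u-y)-(u-y)f(u+y)$, which is nonnegative.
\end{proof}

\begin{lemma}\label{vel}
Estimate \eqref{hu} holds.
\end{lemma}

\begin{proof}
We may take $Q=[\tau,T]\times[r_1,r_2]$ and $L\ge r_2+1$. All constants below are independent of $L$.

\emph{Step 1. The entropy.} Let
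\[
f_L(s)=\Big(\frac{|s|}{1+|s|/L}\Big)^{1-\delta},\qquad\psi_L(s)=\int_0^sf_L.
\]
Lemma \ref{odd} applies to $f_L$. For $s>0$,
\[
\tfrac12\min\{s,L\}^{1-\delta}\le f_L(s)\le\min\{s,L\}^{1-\delta},\qquad|f_L'(s)|\le s^{-\delta},\qquad|f_L''(s)|\le Cs^{-1-\delta}.
\]
Fix a smooth nonincreasing function $\chi$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\psi(s)=\big(1-\chi(|s|/s_0)\big)\psi_L(s).
\]
Then $\psi'$ is bounded, and \eqref{psi} holds with $\Lambda=1$ and with $A$ independent of $L$. The difference $\psi_L-\psi$ has fixed compact support and is bounded in $C^1$. Moreover, $\eta^\psi$, $q^\psi$ and $j^\psi$ vanish when $V\le s_0$. Lemma \ref{odd}, \eqref{cpt} and \eqref{far} therefore give
\begin{gather}
|\eta^\psi|\le C\E,\qquad|q^\psi|\le CL\E,\qquad j^\psi\ge-C\E,\label{o1}\\
q^\psi\ge C^{-1}\rho V^2\min\{V,L\}^{1-\delta}-C(1+\E).\label{o2}
\end{gather}

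\emph{Step 2. The test function.} Let $\omega_0$ be smooth and nondecreasing, with $\omega_0=0$ on $[0,r_1/2]$, $\omega_0'>0$ on $[r_1,r_2]$, and $\omega_0=1$ on $[r_2+1,\infty)$. Put $\omega(r)=\omega_0(r)\chi(r/L)$. Let $\zeta\in C_c^\infty(0,T+1)$ be nonnegative and equal to $1$ on $[\tau,T]$. Testing \eqref{bal} with $\zeta\omega$ gives
\[
\iint\zeta\Big(\omega'q^\psi+\frac kr\omega j^\psi\Big)dxdt=-\iint\zeta'\omega\eta^\psi\,dxdt-\iint\zeta\omega\,\va h^\psi D_r\,dxdt.
\]
We have $|\omega'-\omega_0'|\le C/L$ and $\omega/r\le C$. Hence \eqref{o1} and \eqref{energy} imply
\[
\iint\zeta\omega_0'q^\psi\,dxdt\le C+\Big|\iint\zeta\omega\,\va h^\psi D_r\,dxdt\Big|.
\]
Insert \eqref{dec} and let $n\to\infty$ with $L$ fixed. After an integration by parts, the contribution of $F_r$ tends to zero. The other two terms are bounded by \eqref{rem}, whose constant does not depend on the support of $\omega$. Since $\omega_0'$ is nonnegative and has fixed compact support, \eqref{o2} now gives \eqref{hu}.
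\end{proof}

\begin{proof}[Proof of Theorem \ref{apr}]
Only the last assertion remains. A function $\psi\in C_c^\infty(\R)$ satisfies \eqref{psi} with $\Lambda=1$ and some $A$. By \eqref{bal} and \eqref{dec},
\[
\eta^\psi_t+q^\psi_r=F_r+\Big[\frac kr(j^\psi-q^\psi)-\va\Xi u_rD+R\Big].
\]
The first term tends to zero in $H^{-1}_\loc$. The bracket is bounded in $L^1_\loc$ by \eqref{cpt}, \eqref{far} and \eqref{rem}. By \eqref{cpt} and \eqref{hp}, the functions $\eta^\psi$ and $q^\psi$ are bounded in $L^{p_0}_\loc$, where
\begin{equation}\label{p0}
p_0=\frac{\gamma+1}{1+\alpha}=\min\{\gamma+1,4\}>2.
\end{equation}
We conclude by Murat's lemma \cite{Mu,Ta}: if a sequence is bounded in $W^{-1,p_0}_\loc$ with $p_0>2$, and is the sum of a sequence precompact in $H^{-1}_\loc$ and a sequence bounded in $L^1_\loc$, then it is precompact in $H^{-1}_\loc$.
\end{proof}

\section{Proof of Theorem \ref{main}}

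\subsection{Reduction of Young measures}

Let $\mathbb H=\{(\rho,m):\rho>0\}\cup\{(0,0)\}$. Entropies and their fluxes are regarded as functions on $\mathbb H$ that vanish at $(0,0)$. A bar denotes integration with respect to a probability measure $\nu$ on $\mathbb H$. Tartar's commutation relation is
\begin{equation}\label{com}
\ov{\eta^{\psi_1}q^{\psi_2}-\eta^{\psi_2}q^{\psi_1}}=\ov{\eta^{\psi_1}}\;\ov{q^{\psi_2}}-\ov{\eta^{\psi_2}}\;\ov{q^{\psi_1}}.
\end{equation}
We use the following result of Chen--Perepelitsa \cite[Sections 5--7]{CP1}, which builds on \cite{Di,DCL,LPT,LPS,LW}.

\begin{theorem}\label{red}
Let $\gamma>1$, and let $\nu$ be a probability measure on $\mathbb H$ with $\ov{\rho^{\gamma+1}}+\ov{\rho|u|^3}<\infty$. If \eqref{com} holds for all $\psi_1,\psi_2\in C_c^2(\R)$, then $\nu$ is a Dirac mass.
\end{theorem}

Theorem \ref{apr} falls just short of the cubic moment. The commutation relation itself supplies it.

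\begin{lemma}\label{cubic}
Let $\nu$ be a probability measure on $\mathbb H$ with $\ov{\rho^{\gamma+1}}+\ov{\rho V^p}<\infty$ for all $0\le p<3$. If \eqref{com} holds for all $\psi_1,\psi_2\in C_c(\R)$, then $\ov{\rho V^3}<\infty$. Consequently $\nu$ is a Dirac mass.
\end{lemma}

\begin{proof}
We may assume that $\nu$ is not the Dirac mass at $(0,0)$. Choose a nonnegative $\psi_1\in C_c(\R)$ with $\ov{\eta^{\psi_1}}>0$. Where $\eta^{\psi_1}$ or $q^{\psi_1}$ is nonzero, we have $V\le C(1+z)$. Hence, for any continuous $\psi$ with $|\psi(s)|\le1+s^2$, \eqref{cpt} gives
\begin{equation}\label{dom}
|\eta^{\psi_1}q^\psi-\eta^\psi q^{\psi_1}|\le C\rho^2(1+z)^{3-\sigma}\le C(1+\rho)^{\gamma+1+\alpha}.
\end{equation}
The right side is $\nu$-integrable. This is clear if $\gamma\le3$, since then $\alpha=0$. If $\gamma>3$, it follows from $\gamma+1+\alpha<1+3\theta$ and $\rho V^p\ge\rho^{1+p\theta}$.

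For $0<\delta<\frac12$, let $\psi_\delta(s)=s|s|^{1-\delta}$. Apply \eqref{com} with $\psi_2=\chi(|s|/L)\psi_\delta$ and let $L\to\infty$. By \eqref{dom}, the moment assumptions and dominated convergence, \eqref{com} holds with $\psi_2=\psi_\delta$. Therefore
\[
\ov{\eta^{\psi_1}}\;\ov{q^{\psi_\delta}}\le\big|\ov{q^{\psi_1}}\big|\;\ov{\rho(1+V^2)}+C\,\ov{(1+\rho)^{\gamma+1+\alpha}}.
\]
The right side does not depend on $\delta$. By Lemma \ref{odd}, $q^{\psi_\delta}\ge C^{-1}\rho V^{3-\delta}$. Letting $\delta\to0$ and using Fatou's lemma, we get $\ov{\rho V^3}<\infty$. Theorem \ref{red} now applies.
\end{proof}

\subsection{Convergence}

\emph{Step 1. Convergence almost everywhere.} By Lemma \ref{en} and H\"older's inequality, $(\rho^n,\mathbf m^n)$ is bounded in $L^\infty(0,\infty;L^{p_1}_\loc(\R^N))$, where $p_1=2\gamma/(\gamma+1)>1$. A subsequence of $(\rho^n,m^n)$ generates a Young measure $\nu_{t,r}$ on $[0,\infty)\times\R$. The energy bound and lower semicontinuity show that $\nu_{t,r}$ is carried by $\mathbb H$ for a.e.\ $(t,r)$. In the same way, \eqref{hp}, \eqref{hu} and monotone convergence in $L$ give
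\begin{equation}\label{mom}
\ov{\rho^{\gamma+1}}+\ov{\rho V^p}\in L^1_\loc(\Q)\qquad\text{for all }0\le p<3.
\end{equation}

For $\psi\in C_c^\infty(\R)$, the functions $\eta^\psi$ and $q^\psi$, extended by zero to $\{\rho=0\}$, are continuous in $(\rho,m)$ by \eqref{cpt}. Along the sequence they are bounded in $L^{p_0}_\loc$, with $p_0>2$ as in \eqref{p0}, so their products are equi-integrable. Theorem \ref{apr} and the div--curl lemma \cite{Ta} give \eqref{com} almost everywhere, for each pair $\psi_1,\psi_2\in C_c^\infty(\R)$. By a countable dense family and \eqref{cpt}, the relation holds outside one null set for all $\psi_1,\psi_2\in C_c(\R)$.

Lemma \ref{cubic} shows that $\nu_{t,r}$ is a Dirac mass for a.e.\ $(t,r)$. Hence a further subsequence converges almost everywhere to a pair $(\rho,m)$ with values in $\mathbb H$. The bound in $L^{p_1}$ gives convergence in $L^1_\loc([0,\infty)\times\R^N)$. Assertion (i) follows from \eqref{energy} and Fatou's lemma, and (iii) is \eqref{mom}.

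\emph{Step 2. Nonlinear quantities.} We claim that
\begin{equation}\label{conv}
J(\rho^n,u^n)\to J(\rho,u)\quad\text{in }L^1_\loc(\Q)
\end{equation}
for every continuous function $J$ with $|J|\le C\rho(1+V^2)$. The truncation $J\chi(V/L)$ is bounded, and it converges almost everywhere. On $\{\rho=0\}$ this holds because it is at most $C_L\rho^n$ in modulus. The remainder is supported in $\{V\ge L\}$, where
\[
|J|\le CL^{\delta-1}\rho V^2\min\{V,L\}^{1-\delta}.
\]
By \eqref{hu} and \eqref{mom}, its norm in $L^1(Q)$ is $O(L^{\delta-1})$, both as $n\to\infty$ and for the limit. This proves \eqref{conv}, and in particular (ii).

\emph{Step 3. The equations away from the origin.} By \eqref{bc}, the extended flows satisfy the continuity equation in all of $\R^N$. It is linear in $(\rho,\mathbf m)$, so it passes to the limit together with its initial datum.

Let $\phi\in C_c^\infty([0,\infty)\times(0,\infty))$, and test the momentum equation with $\phi$. The viscous term $\va\iint D\di\phi\,dxdt$ is $O(\sqrt\va)$. The nonlinear terms converge on $\{t\ge\tau\}$ by (ii). Their integrals over $\{t<\tau\}$ are $O(\tau)$, uniformly in $n$, by Lemma \ref{en}. Hence
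\begin{equation}\label{weak}
\iint\big(m\phi_t+\rho u^2\phi_r+P\di\phi\big)\,dxdt+\int m_0\phi(0,r)\,dx=0.
\end{equation}

\emph{Step 4. The origin.} Let $\Phi$ be a test field as in Definition \ref{def}, and let $\phi(t,r)$ be the mean of $\Phi\cdot x/|x|$ over the sphere $|x|=r$. The momentum identity in Definition \ref{def} is exactly \eqref{weak} for this $\phi$. The function $\phi$ is smooth on $[0,\infty)^2$ and vanishes at $r=0$, so $|\phi|\le Cr$.

By Step 3, \eqref{weak} holds for $\phi^d=(1-\chi(r/d))\phi$, for every $d>0$. The functions $\phi^d_t$, $\phi^d_r$ and $\phi^d/r$ are bounded uniformly in $d$. Since the limit has finite energy, dominated convergence as $d\to0$ gives \eqref{weak} for $\phi$. Theorem \ref{main} is proved. \qed

\subsection{Flows in the whole space}

We prove Corollary \ref{whole}. Write $U^n$ for the pair $(\rho^{\va_n},\mathbf m^{\va_n})$, and let $U^{n,i}$, $i\ge1$, be the annular flows that converge to it. All these functions, and their initial data, lie in fixed bounded subsets of $L^{p_1}_\loc$. On such sets weak convergence is metrizable.

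Choose $i_n$ so that, for every $i\ge i_n$, the flow $U^{n,i}$ has $a\le1/n$ and $b\ge n$, and it and its datum are within weak distance $1/n$ of $U^n$ and its datum. By Theorem \ref{main}, after passing to a subsequence, $U^{n,i_n}$ converges to a finite energy solution $U$ of the Euler equations with data $(\rho_0,\mathbf m_0)$.

Let $K\subset[0,\infty)\times\R^N$ be compact. By weak lower semicontinuity, there are indices $i_n'\ge i_n$ with
\[
\|U^n-U\|_{L^1(K)}\le\|U^{n,i_n'}-U\|_{L^1(K)}+\frac1n.
\]
The sequence $U^{n,i_n'}$ converges weakly to $U$, and it is precompact in $L^1_\loc$ by Theorem \ref{main}. Hence the right side tends to zero. \qed

\section{Proof of Theorem \ref{adm}}

The limit in Corollary \ref{whole} is itself a limit of annular flows, so it suffices to consider the sequence of Theorem \ref{main}. We approximate the energy by entropies whose generating functions have linear growth.

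Fix a smooth even function $\Psi$ with $\Psi(0)=0$ and $\Psi''(s)=\chi(|s|)$. For $\Lambda\ge1$, put
\[
\psi^\Lambda(s)=\Lambda^2\Psi(s/\Lambda).
\]
Then $\psi^\Lambda$ is convex and equals $s^2/2$ for $|s|\le\Lambda$. It satisfies \eqref{psi} with $\delta=\frac14$ and with $A$ independent of $\Lambda$. We write $\eta^\Lambda,q^\Lambda,j^\Lambda$ for the corresponding functions.

The first lemma says that little dissipation occurs near any one large level of the pressure.

\begin{lemma}\label{lev}
After passing to a subsequence, the limits
\[
\Gamma_i=\lim_{n\to\infty}\va\int_0^\infty\!\!\int D^2\,\vartheta_{2^i}(M)\,dxdt
\]
exist for all $i\ge0$, and $\Gamma_i\to0$ as $i\to\infty$.
\end{lemma}

\begin{proof}
The limits exist along a diagonal subsequence by \eqref{energy}. Summing two geometric series gives $\sum_i\vartheta_{2^i}(y)\le C$ for all $y>0$. Hence $\sum_i\Gamma_i\le CE_0$.
\end{proof}

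\begin{lemma}\label{trunc}
Let $\phi\in C_c^\infty(\Q)$ be nonnegative, and let $\Lambda=2^i$. Then the limit $(\rho,m)$ satisfies
\begin{equation}\label{tr}
-\iint\Big(\eta^\Lambda\phi_t+q^\Lambda\phi_r+\frac krj^\Lambda\phi\Big)dxdt\le C\,\Gamma_i^{1/2},
\end{equation}
where $C$ depends on $\phi$ but not on $i$.
\end{lemma}

\begin{proof}
For the viscous flows, \eqref{bal} and \eqref{dec} show that the left side of \eqref{tr} equals
\[
\iint\phi\,\big(F_r-\va\Xi u_rD+R\big)\,dxdt.
\]
The functions $\eta^\Lambda,q^\Lambda,j^\Lambda$ are bounded by $C\Lambda\rho(1+V^2)$, so the left side converges by \eqref{conv}. The contribution of $F_r$ tends to zero. That of $R$ is at most $C\Gamma_i^{1/2}$ in the limit, by Lemma \ref{visc}(iii).

For the middle term, Lemma \ref{visc}(ii) gives $0\le\Xi\le1$, and $\Xi=0$ unless $|u|\le2\Lambda+Z$. Moreover,
\[
-u_rD=-u_r^2-\frac kruu_r\le\frac{k^2u^2}{4r^2},\qquad Z^2\le C(1+M)\le C(1+P+\va|D|).
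\]
On the support of $\phi$, it follows that
\[
-\va\Xi u_rD\le C\va\big(\Lambda^2+P+\va|D|\big).
\]
By Lemma \ref{en}, the right side tends to zero in $L^1$. This proves \eqref{tr}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adm}]
Let $\phi\ge0$ be a test function such that $\rho V^3$ is integrable on its support. Since $|\psi^\Lambda(s)|\le s^2/2$ and $|(\psi^\Lambda)'(s)|\le|s|$, we have
\[
|\eta^\Lambda|\le\rho V^2,\qquad|q^\Lambda|+|j^\Lambda|\le C\rho V^3,
\]
uniformly in $\Lambda$. Where $V\le\Lambda$, the functions $\eta^\Lambda$ and $q^\Lambda$ coincide with the energy and the flux in \eqref{locen}, and $j^\Lambda=0$. Let $i\to\infty$ in \eqref{tr}. Dominated convergence and Lemma \ref{lev} give \eqref{locen}.
\end{proof}

\end{document}
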